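\documentclass[11pt]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\rG}{\mathrm G}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\GSO}{\mathrm{GSO}}
\newcommand{\PGSO}{\mathrm{PGSO}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\tG}{\widetilde G}
\newcommand{\tP}{\widetilde{\PGSO_8}}
\newcommand{\tpi}{\widetilde\pi}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
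\newcommand{\cF}{\mathcal F}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fb}{\mathfrak b}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fp}{\mathfrak p}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\sss}{\mathrm{ss}}
\newcommand{\st}{\mathrm{st}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Std}{Std}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}

\title[Endoscopy for $\rG_2$ in positive characteristic]{Endoscopic character identities for $\rG_2$\\ over local function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a local field of characteristic $p>0$, with $p$ arbitrary.
We prove that the tempered fibres of the Genestier--Lafforgue parametrization of $\rG_2(F)$ are indexed by the irreducible representations of the component group and satisfy the endoscopic character identities, including the identities twisted by triality on $\PGSO_8$.
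This gives the local Langlands correspondence for $\rG_2(F)$, and extends a theorem of Takanashi from $p$-adic fields to all non-archimedean local fields.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Over a $p$-adic field, the local Langlands correspondence for $\rG_2$ is a theorem of Gan and Savin \cite{GS}, which followed work of Harris--Khare--Thorne \cite{HKT} on generic supercuspidal representations.
Takanashi \cite{Tak1} proved that its packets satisfy the endoscopic character identities, both the ordinary ones and those twisted by a triality automorphism $\theta$ of $\PGSO_8$.
Both works use automorphic forms over number fields.

Now let $F$ be a local field of characteristic $p>0$.
Genestier and Lafforgue \cite{GeL} attach a semisimple parameter $\cL(\pi)$ to every irreducible representation $\pi$ of a reductive group over $F$.
Aubert and Xu \cite{AX} construct a correspondence for $\rG_2$ when $p\ne2,3$, and Suzuki and Xu \cite{SX} study the stability of its packets.
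The method of close fields has given the correspondence for $\mathrm{GSp}_4$ \cite{Gan} and for split classical groups \cite{GV}, under restrictions on $p$.
In this paper we impose no restriction on $p$.

\subsection*{The first main theorem: Character identities in characteristic $p$}

Let $\iota\colon\rG_2(\C)\to\Spin_8(\C)$ be the inclusion of the fixed points of triality.
For an $L$-parameter $\phi$ of $\rG_2$, let $\phi^{\sss}$ be its semisimplification and $\cS_\phi$ the component group of its centralizer.
For an endoscopic group $H$, let $s_H$ be the element defining it, $\iota_H$ the embedding of dual groups, and $S^H_{\phi^H}$ the stable character of a parameter $\phi^H$.

\begin{theorem}\label{thm:main}
Let $F$ be a local field of characteristic $p>0$, and let $\phi$ be a tempered $L$-parameter for $\rG_2(F)$.
Let $\Pi_\phi$ be the set of irreducible tempered representations $\sigma$ of $\rG_2(F)$ with $\cL(\sigma)=\phi^{\sss}$.
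Let $\Pi_{\iota\phi}$ be the set of irreducible tempered representations $\pi$ of $\PGSO_8(F)$ with $\cL(\pi)=\iota\circ\phi^{\sss}$.
\begin{enumerate}
\item The sets $\Pi_\phi$ partition the tempered dual of $\rG_2(F)$.
There is a unique bijection $\sigma\mapsto\rho_\sigma$ from $\Pi_\phi$ to $\Irr(\cS_\phi)$ such that
$S^{\rG_2}_\phi=\sum_\sigma\dim\rho_\sigma\tr\sigma$ is stable and
\[
\sum_{\sigma\in\Pi_\phi}\tr\rho_\sigma(s_H)\tr\sigma(f)=S^H_{\phi^H}(h)
\]
whenever $H$ is $\SO_4$ or $\PGL_3$, $\phi=\iota_H\circ\phi^H$, and $f$ and $h$ match.
\item The set $\Pi_{\iota\phi}$ is finite. Each member $\pi$ is invariant under all outer automorphisms and has a canonical extension $\tpi$ to $\PGSO_8(F)\rtimes\theta$. For matching $f$ and $h$,
\[
\sum_{\pi\in\Pi_{\iota\phi}}\tr\tpi(f)=S^{\rG_2}_\phi(h).
\]
If $H=\SO_4$ and $\phi=\iota_H\circ\phi^H$, there are signs $\langle s_H,\pi\rangle$ such that, for matching $f$ and $h$,
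\[
\sum_{\pi\in\Pi_{\iota\phi}}\langle s_H,\pi\rangle\tr\tpi(f)=S^{H}_{\phi^H}(h).
\]
\item A member $\sigma$ of $\Pi_\phi$ is generic if and only if $\rho_\sigma=\mathbf 1$. It is square-integrable if and only if $\phi$ is discrete, and then its formal degree is
\begin{equation}\label{eq:HII}
d(\sigma)=\frac{\dim\rho_\sigma}{|\cS_\phi|}\,|\gamma(0,\Ad\circ\phi,\psi)|.
\end{equation}
\end{enumerate}
\end{theorem}

In \eqref{eq:HII} the character $\psi$ has conductor $\cO_F$, and the Haar measure is that of Section~\ref{sec:notation}.
The proper Levi subgroups of $\rG_2$ are $\GL_2$ and the torus, so the Langlands classification gives the following consequence.

\begin{corollary}
There is a canonical bijection between the irreducible smooth representations of $\rG_2(F)$ and the pairs $(\phi,\rho)$, up to conjugacy, where $\phi$ is an $L$-parameter and $\rho\in\Irr(\cS_\phi)$. The Genestier--Lafforgue parameter of the representation attached to $(\phi,\rho)$ is $\phi^{\sss}$.
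\end{corollary}

\subsection*{The second main theorem: Transfer and close fields}

The identities above apply to every test function $f$, and they are limits of the identities in characteristic zero.

\begin{theorem}[Theorems~\ref{thm:limit} and~\ref{thm:transfer}]\label{thm:second}
Let $F$ be a local field of characteristic $p>0$.
\begin{enumerate}
\item Let $F_i$ be $p$-adic fields approximating $F$. Under the isomorphisms of Deligne and Kazhdan, the packets $\Pi_\phi$ and $\Pi_{\iota\phi}$, with the labels $\rho_\sigma$ and $\langle s_H,\pi\rangle$, correspond for large $i$ to those of Gan--Savin and Takanashi over $F_i$.
\item For each endoscopic datum in Theorem~\ref{thm:main}, every test function has a transfer. Two functions match if and only if they satisfy the character identities for all tempered parameters.
\end{enumerate}
\end{theorem}

We pass to the limit in the character identities over $F_i$. Three difficulties arise.
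First, the packets over $F_i$ might have unbounded depth. We exclude this for $\rG_2$ by showing that a discrete series representation of large depth has formal degree divisible by a large power of $p$.
Second, a limit might depend on a subsequence. The twisted identity reduces this question to $\PGSO_8$, where Plancherel measures settle it.
Third, the limit is an identity on regular elements only, so we need characters to be locally integrable.
In positive characteristic this is proved for large $p$ in \cite{CGH}, under hypotheses that include $p\nmid|W|$ in \cite{Tsai}, and for cuspidal representations of $\GL_n$ in \cite{AAGKS}; see also \cite{Trunc}.
We need $p=2,3$ and a twisted space, so we include a proof.
Once transfer is available, a simple twisted trace formula identifies the resulting parameters with those of Genestier--Lafforgue.

Treating a sequence of close fields as one family is an idea of Li-Huerta \cite{LH}. Bartling and Ito \cite{BI} used it to compare unramified standard transfer factors and to prove the fundamental lemma in characteristic $p$. The formal degree formula was carried across close fields for other groups in \cite{Kri}.

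\begin{remark}
We use the main results of \cite{Tak1,Tak2}. They rest on the twisted weighted fundamental lemma, for which see Halleck-Dub\'e \cite{HD}. We make no further hypothesis.
Our results are local: we do not prove function field analogues of the global multiplicity formulas in \cite{Tak1}.
\end{remark}

\part{Preliminaries}

\section{General notation}\label{sec:notation}

\subsection{Fields and groups}

Let $E$ be a non-archimedean local field of any characteristic, with valuation $v$, integers $\cO$, maximal ideal $\fp=(\varpi)$, and residue field of order $q$. The letter $F$ is reserved for characteristic $p$.
Parameters are defined on $W_E\times\SL_2(\C)$, and $\phi^{\sss}(w)=\phi(w,\diag(|w|^{1/2},|w|^{-1/2}))$.
We call $\phi$ \emph{$n$-ramified} if it is trivial on the ramification group $I_E^n$.
Up to unramified twist, a split group has finitely many $n$-ramified discrete parameters.

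A parameter for $\rG_2$ is determined by its composite with the $7$-dimensional representation $\Std$. This is \cite[Lemma 2.4]{Tak1}, whose proof concerns only subgroups of $\rG_2(\C)$.
A tempered parameter for $\GL_n$ is determined by its semisimplification. Hence a tempered parameter $\phi$ for $\rG_2$ is determined by
\[
\lambda_\phi=\mathbf 1\oplus\Std\circ\phi^{\sss}.
\]

Our groups $G$ are split and pinned over $\Z$, with Borel pair $(B,T)$.
We use the Haar measure of an invariant top form over $\Z$. On a torus we use the form $\bigwedge d\log\chi_j$, for a basis $\chi_j$ of its characters.
Put $K=G(\cO)$. Let $K_m$ be its $m$-th congruence subgroup, $m\ge1$, and $e_m$ the corresponding idempotent.
A representation \emph{has level $m$} if its $K_m$-fixed vectors generate it, and a test function has level $m$ if it is bi-$K_m$-invariant.
The irreducible representations of level $m$ fill out finitely many Bernstein components. For semisimple $G$, only finitely many of them are square-integrable.
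\begin{equation}\label{eq:morita}
\parbox{0.85\textwidth}{For every test function $f$ there is one of level $m$ with the same traces on the irreducible representations of level $m$.}
\end{equation}
Indeed, write the projection of $f$ to these components as $\sum a_j*e_m*b_j$, and take $\sum e_m*b_j*a_j*e_m$. This also works on a twisted space.

Let $\theta$ be a pinned triality automorphism of $\PGSO_8$, and put $\tP=\PGSO_8\rtimes\theta$. We number the simple roots so that $\theta$ fixes $\alpha_2$.
An irreducible representation $\pi$ invariant under the group $S_3$ of pinned automorphisms extends to $\PGSO_8(E)\rtimes S_3$. The restriction $\tpi$ of an extension to $\tP(E)$ is independent of choices. This is the \emph{canonical extension} of \cite[Section 6]{Tak1}.

\subsection{Endoscopic pairs}

Let $H$ be $\rG_2$, $\SO_4$ or $\PGL_3$. Then $\widehat H$ is the centralizer of an element $s_H\in\rG_2(\C)$ of order $1$, $2$ or $3$.
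Every other semisimple element has as centralizer a proper Levi subgroup, with connected centre. So each element of $\cS_\phi$ is represented by a conjugate of some $s_H$.
An \emph{endoscopic pair} $(\tG,H)$ is one of
\[
(\rG_2,\rG_2),\quad(\rG_2,\SO_4),\quad(\rG_2,\PGL_3),\quad(\tP,\rG_2),\quad(\tP,\SO_4).
\]
We write $\tG=G\theta$, with $\theta=1$ when $G=\rG_2$.

Let $\phi^H$ be tempered. For $H=\PGL_3$, let $S^H_{\phi^H}$ be the character of the corresponding representation.
For $H=\SO_4$, lift $\phi^H$ to a pair of tempered parameters for $\GL_2$ with the same determinant. They define a representation of $\GSO_4(E)=(\GL_2(E)\times\GL_2(E))/E^\times$. Its restriction to $\SO_4(E)$ is a finite sum of irreducible tempered representations \cite{Hen}. These form the packet of $\phi^H$, and $S^H_{\phi^H}$ is the character of the restriction, as in \cite[Appendix A]{Tak1}.

\subsection{Standard parameters}\label{sec:std}

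Let $\pi$ be an irreducible representation of $\PGSO_8(E)$, and $\tau$ a supercuspidal representation of $\GL_r(E)$ with parameter $\phi_\tau$.
Let $\mu(s,\tau,\pi)$ be the Plancherel measure of $\tau|\det|^s\otimes\pi$, for the Levi subgroup $\GL_r\times\GSO_8$ of $\GSO_{2r+8}$.
There is a self-dual semisimple $8$-dimensional representation $\lambda=\lambda(\pi)$ of $W_E$ such that, for all $\tau$ and up to a monomial in $q^{-s}$,
\[
\mu(s,\tau,\pi)=\gamma(s,\phi_\tau\otimes\lambda)\,\gamma(-s,\phi_\tau^\vee\otimes\lambda)\,\gamma(2s,\wedge^2\phi_\tau)\,\gamma(-2s,\wedge^2\phi_\tau^\vee).
\]
In characteristic zero, $\lambda(\pi)$ is the semisimplification of Arthur's parameter for $\pi|_{\SO_8}$ \cite[Chapter 2]{Art13}.
In characteristic $p$, it is $\Std\circ\cL(\pi)$, by \cite[Corollary 6.4]{GL} and the local-global compatibility in \cite{GeL}.
In both cases $\lambda(\pi)$ depends only on the cuspidal support of $\pi$, and $\lambda(\pi)|_{I_E}$ only on its Bernstein component.

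Let $n(s)$ be the multiplicity of $\phi_\tau^\vee|\cdot|^{-s}$ in $\lambda$. The product of the first two factors has order $2n(s)-n(s-1)-n(s+1)$ at $s$. Since $n(s)=0$ for large $\operatorname{Re}s$, the function $\mu(\cdot,\tau,\pi)$ determines all the numbers $n(s)$.

\section{Norms and endoscopic transfer}\label{sec:norms}

Let $T_0$ and $W$ be the maximal torus and Weyl group of $\rG_2$, and put $\fc=T_0/W\cong\A^2_\Z$.
For $G=\PGSO_8$, duality identifies $T/(1-\theta)T$ with $T_0$, and the $\theta$-fixed Weyl group with $W$.
In both cases we have a $G$-invariant norm map $\cN\colon\tG\to\fc$.
For $\tP$, its coordinates are the traces on the Weyl modules of highest weights $\omega_2$ and $\omega_1+\omega_3+\omega_4$.
Let $D$ denote the Weyl discriminant on $\fc$ and its pullback to $\tG$. Then
\[
D(t\theta)=\det(1-\Ad(t\theta)\mid\fg/\ft)\qquad(t\in T).
\]
\emph{Regular} means $D\neq0$.

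\begin{lemma}\label{lem:norm}
\begin{enumerate}
\item The map $\cN$ has a section over $\Z$.
\item Over $\fc_{\reg}$ it is smooth, each geometric fibre is one orbit, and the centralizers $G_\gamma$ are tori geometrically conjugate to $T^\theta$.
\item Let $k$ be a non-archimedean local field or a global function field, and let $\gamma\in\tG_{\reg}(k)$. The $G(k)$-orbits of rational points in the fibre through $\gamma$ are parametrized by $H^1(k,G_\gamma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $\rG_2$ this is Steinberg's cross-section \cite[Section 7]{Ste65}. We adapt his argument to triality.
Let $x_j$ and $n_j$ be the root subgroup and Weyl representative of $\alpha_j$, and consider $x_1(y_1)n_1x_2(y_2)n_2\theta$.
A weight $\mu$ contributes to its trace only if $\mu-\theta\mu\in\Z\alpha_1+\Z\alpha_2$. Applying $1+\theta+\theta^2$ shows that then $\theta\mu=\mu$.
The diagonal block of $x_j(y_j)n_j$ at $\mu$ vanishes if $\langle\mu,\alpha_j^\vee\rangle<0$. Otherwise it is $y_j^{\langle\mu,\alpha_j^\vee\rangle}$ times a constant matrix.
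So only the $\theta$-fixed dominant weights $0$, $\omega_2$ and $\omega_1+\omega_3+\omega_4$ contribute. The two traces are therefore $\pm y_2+c$ and $\pm y_1+c'y_2+c''$, which define an automorphism of $\A^2_\Z$.

(2) Over an algebraically closed field, $\gamma$ normalizes a Borel subgroup \cite[7.2]{Ste68}. So it is conjugate to $ut\theta$, with $u$ in the unipotent radical of $B$.
If $D(\gamma)\ne0$, then $1-\Ad(t\theta)$ is invertible on the sum of the root spaces. Thus $\gamma$ is conjugate to $t\theta$, and the conjugation map $G\times T\theta\to\tG$ is smooth at $(1,t\theta)$.
Now $T^\theta$ is a torus because $\theta$ permutes a basis of $X^*(T)$, and $W$ acts freely on $T_{0,\reg}$ because $\rG_2$ is simply connected. The assertions follow.

(3) The orbits correspond to the kernel of $H^1(k,G_\gamma)\to H^1(k,G)$. The lattice $X_*(T)^\theta$ lies in the coroot lattice, so $G_\gamma\to G$ lifts to $G_{\mathrm{sc}}$. Finally $H^1(k,G_{\mathrm{sc}})=1$, by Kneser and Bruhat--Tits in the local case and by Harder \cite{Har} in the global case.
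\end{proof}

Put $\fc_H=T_0/W_H$, and let $\fc_{H,\reg}$ and $H_{\reg}$ be the inverse images of $\fc_{\reg}$.
The map $\fc_{H,\reg}\to\fc_{\reg}$ is finite \'etale. The map $H_{\reg}\to\fc_{H,\reg}$ is smooth and surjective on $E$-points. For $\PGL_3$ and $\SO_4$, surjectivity is seen by embedding \'etale algebras into matrix algebras.
A function on $H_{\reg}(E)$ is \emph{stable} if it factors through $\fc_{H,\reg}(E)$.

Let $\Delta(\delta,\gamma)$ be the Whittaker-normalized transfer factor without $\Delta_{\mathrm{IV}}$, with the conventions of \cite{Tak1}.
It is a product of terms $\Delta_{\mathrm I}$, $\Delta_{\mathrm{II}}$, $\Delta_{\mathrm{III}}$; the $\epsilon$-factor is trivial because $G$ and $H$ are split.
The formulas of \cite{LS}, \cite[Section 5.3]{KS99} and \cite{KS12} involve only tori and separable extensions, and we use them in every characteristic.
For $H=\rG_2$, the factor equals $1$ on related pairs.
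In general, as $\gamma$ varies over a fibre of $\cN$, it transforms by the character of $H^1(E,G_\gamma)$ defined by $s_H$.

Put
\[
O(\gamma,f)=|D(\gamma)|^{1/2}\int_{G_\gamma(E)\backslash G(E)}f(g^{-1}\gamma g)\,dg.
\]
Define $O(\delta,h)$ similarly on $H$, using its discriminant $D^H$. Let $O^{\st}$ be the sum of $O$ over the rational classes in a fibre.
We say that $f$ and $h$ \emph{match} if
\[
O^{\st}(\delta,h)=\sum_\gamma\Delta(\delta,\gamma)\,O(\gamma,f)\qquad(\delta\in H_{\reg}(E)).
\]
In \cite[Section 1.3]{Tak1}, the twisted discriminant, the measure on $G_\gamma$ and the constant $d(\theta)$ contribute extra factors $|3|^{1/2}$, $|3|^{-1}$ and $|3|^{1/2}$. They cancel, so the two definitions agree for $p$-adic fields. Ours also makes sense in characteristic $3$.

For a stable function $u$ on $H_{\reg}(E)$, put
\[
u^{\tG}(\gamma)=\sum_\delta\Delta(\delta,\gamma)\,|D^H(\delta)/D(\gamma)|^{1/2}\,u(\delta),
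\]
where $\delta$ runs over the stable classes related to $\gamma$.

\begin{lemma}\label{lem:weyl}
The functions $f$ and $h$ match if and only if $\int fu^{\tG}=\int hu$ for all $u\in C_c^\infty(\fc_{H,\reg}(E))$.
If they match, this equality also holds for every locally constant $u$ on $\fc_{H,\reg}(E)$ such that $u$ and $u^{\tG}$ are locally integrable on $H(E)$ and $\tG(E)$.
\end{lemma}

\begin{proof}
Integrate along the fibres of the smooth maps to $\fc_{\reg}$ and $\fc_{H,\reg}$. The two integrals are the pairings of $|D^H|^{1/2}u$ with the two sides of the matching condition, for the measure induced by the invariant form on $T_0$. Both sides are locally constant, which gives the first assertion. For the second, truncate to $v(D)\le d$ and use dominated convergence.
\end{proof}

\section{The results in characteristic zero}

\begin{theorem}[Gan--Savin, Takanashi, Xu]\label{thm:zero}
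Let $E$ be a $p$-adic field, and let $\phi$ run over the tempered parameters for $\rG_2(E)$.
\begin{enumerate}
\item The tempered dual of $\rG_2(E)$ is the disjoint union of packets $\Pi_\phi$, with bijections $\sigma\mapsto\rho_\sigma$ onto $\Irr(\cS_\phi)$. Part (3) of Theorem~\ref{thm:main} holds, and $|\cS_\phi|\le8$.
If $\phi$ is the parameter of a tempered representation $\tau$ of a proper Levi subgroup, then $\Pi_\phi$ is the set of constituents of $\Ind\tau$, and $S^{\rG_2}_\phi=\tr\Ind\tau$.
\item An irreducible tempered representation $\pi$ of $\PGSO_8(E)$ lies in the distinguished packet $\Pi_{\iota\phi}$ if and only if
\begin{equation}\label{eq:char}
\lambda(\pi)=\lambda(\pi^\theta)=\lambda(\pi^{\theta^2})=\lambda_\phi.
\end{equation}
Its members are invariant under $S_3$.
\item If $\iota\circ\phi$ is discrete, then $\cS_\phi$ is an elementary abelian $2$-group, and $\Pi_{\iota\phi}$ consists of discrete series representations, indexed by the characters $\langle\cdot,\pi\rangle$ of $\cS_\phi$.
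Otherwise $\iota\circ\phi$ is the parameter of a tempered representation $\tau$ of a proper Levi subgroup, and $\Pi_{\iota\phi}$ is the set of constituents of $\Ind\tau$. This Levi subgroup is a product of general linear groups modulo a split central torus.
\item Let $(\tG,H)$ be an endoscopic pair and $\phi=\iota_H\circ\phi^H$. Put
\[
I^{\rG_2}_{\phi^H}=\sum_{\sigma\in\Pi_\phi}\tr\rho_\sigma(s_H)\tr\sigma,\qquad
I^{\tP}_{\phi^H}=\sum_{\pi\in\Pi_{\iota\phi}}\langle s_H,\pi\rangle\tr\tpi,
\]
where $\langle s_H,\pi\rangle=\pm1$ is Xu's pairing. Then $S^H_{\phi^H}$ is stable, and $I^{\tG}_{\phi^H}(f)=S^H_{\phi^H}(h)$ for matching $f$ and $h$.
\end{enumerate}
\end{theorem}

Part (1) is in \cite{GS}, completed in \cite[Section 29]{Tak1} for $p=3$. The formula \eqref{eq:HII} is the main theorem of \cite{Tak2}, whose hypothesis is proved in \cite{Tak1}.
Part (2) combines \cite[Theorems 5.3 and 5.5]{Tak1} with the fact that $\lambda_\phi$ determines $\phi$.
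For (3), see \cite[Sections 2, 10 and 30]{Tak1} and the compatibility of Xu's packets with induction \cite{Xu}.
Part (4) is \cite[Theorem 31.1]{Tak1}. By Lemma~\ref{lem:weyl}, it gives the identity of functions on regular elements
\begin{equation}\label{eq:fn}
I^{\tG}_{\phi^H}=(S^H_{\phi^H})^{\tG}.
\end{equation}

\begin{lemma}\label{lem:density}
Let $E$ be $p$-adic. If $S^H_{\phi^H}(h)=0$ for all tempered $\phi^H$, then the regular stable orbital integrals of $h$ vanish.
\end{lemma}

\begin{proof}
For $\PGL_3$ this is Kazhdan's density theorem \cite{Kaz1}. For $\SO_4$, stable conjugacy is conjugacy under $\GSO_4(E)$. Extend $h$ to $\GSO_4(E)$ by a small compact open subgroup of the centre, and apply the same theorem there.

For $\rG_2$, by \cite[Section 6]{Art96} it suffices to show that a stable elliptic tempered virtual character is a combination of the $S^{\rG_2}_\phi$.
It is a combination of discrete series characters \cite[Corollary 15.2]{Tak1}. Fourier inversion on the groups $\cS_\phi$ makes it a combination of the $I^{\rG_2}_{\phi^H}$, with $\phi^H$ discrete.
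The endoscopic decomposition of an elliptic character is unique \cite[XI.4]{MW16}, so the terms with $H\ne\rG_2$ sum to zero.
\end{proof}

\part{Local harmonic analysis}

\section{Regularity of characters}\label{sec:regularity}

In this section $E$ is arbitrary. The space $\tG=G\theta$ is either $\tP$, or a split semisimple group with $\theta=1$ and $D$ its own discriminant.
Fix a closed embedding $G\subset\GL_l$ over $\Z$.
Let $\Omega_r$ be the set of $x\theta\in\tG(E)$ such that $\varpi^rx$ and $\varpi^rx^{-1}$ are integral, and let $\Omega_{r,d}\subset\Omega_r$ be the subset where $v(D)\le d$.

The first lemma is Harish-Chandra's submersion principle \cite{HC}, proved by the argument of Prasad \cite{Pra}.

\begin{lemma}\label{lem:submersion}
Over an algebraically closed field, let $D(\gamma)\ne0$. The map $G\times B\to\tG$, $(x,b)\mapsto x\gamma x^{-1}b$, is smooth and surjective.
\end{lemma}

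\begin{proof}
The cokernel of the differential at $(x,b)$ is dual to the space of linear forms on $\fg$ that vanish on $\fb$ and are fixed by $x\gamma x^{-1}$.
As in Lemma~\ref{lem:norm}(2), $\gamma$ is conjugate to some $t\theta$ with $1-\Ad(t\theta)$ invertible on the sum of the root spaces. So such a form is fixed by a maximal torus, and its coadjoint orbit is closed.
But a form vanishing on $\fb$ has $0$ in the closure of its $T$-orbit. Hence the form is zero.
The image of the map is open and is a union of $B$-double cosets. It contains $B\theta$, which lies in the closure of every double coset. So it is all of $\tG$.
\end{proof}

\begin{proposition}\label{prop:constancy}
Given $m$ and $r$, there is $c>0$, independent of $E$, with the following property. Let $\tpi$ be an admissible representation of $\tG(E)$ of level $m$, and let $d\ge0$ and $N\ge c(d+1)$.
If $f$ is supported in $\Omega_{r,d}$ and invariant under conjugation by $K$, then $\tpi(f)=e_N\tpi(f)$.
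Consequently, the character of $\tpi$ is given on $\Omega_{r,d}$ by the function $\tr(e_N\tpi(\gamma))$.
\end{proposition}

\begin{proof}
The constants $c_j$ below depend only on $m$ and $r$. Put $B_n=B(\cO)\cap K_n$.
For $\gamma\in\Omega_{r,d}$, write the map $\Phi(x,b)=\gamma^{-1}x\gamma x^{-1}b$ near $(1,1)$ in the coordinates of the big cell. Its differential is
\[
A(X,Y)=(\Ad\gamma^{-1}-1)X+Y,\qquad (X,Y)\in\fg\oplus\fb.
\]
By Lemma~\ref{lem:submersion} and the Nullstellensatz, a power of $D$ lies in the ideal of $\Z[\tG]$ generated by the maximal minors of $A$.
So $A$ has a right inverse $A'$ of norm at most $q^{c_1(d+1)}$.
The Taylor coefficients of $\Phi$ of degree $j$ have valuation at least $-c_2j$.
Thus for a suitable $n=c_3(d+1)\ge m$, the map $\mathrm{id}+A'(\Phi-A)$ is an isometry of the lattice $\Lambda=\varpi^n(\fg\oplus\fb)(\cO)$, and $\Phi$ is its composite with $A$.
Hence $\Phi$ carries the Haar measure of $K_n\times B_n$ to a Haar measure on the lattice $A\Lambda$, which contains $\varpi^{n+c_1(d+1)}\fg(\cO)$.

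Let $\nu_\gamma$ be the image of the probability Haar measure of $K_n\times B_n$ under $(x,b)\mapsto x\gamma x^{-1}b$.
We have shown that it is right invariant under $K_{n+c_1(d+1)}$. As it is supported in $\Omega_r$, it is left $K_N$-invariant for $N\ge c(d+1)$.
For a vector $w$ fixed by $B_m$, we obtain
\[
\tpi(f)w=\int f(\gamma)\,\tpi(\nu_\gamma)w\,d\gamma=e_N\tpi(f)w.
\]
By the Cartan decomposition, the representation is spanned by the vectors $kaw'$, where $k\in K$, $w'$ is fixed by $K_m$, and $a\in T(E)$ satisfies $a^{-1}B_ma\subset B_m$.
The vector $aw'$ is fixed by $B_m$, and both $\tpi(f)$ and $e_N$ commute with $K$. This proves the first assertion. The second follows by averaging a test function under $K$.
\end{proof}

The next proof computes characters on the building, in the spirit of \cite{SS,MS}.

\begin{proposition}\label{prop:integrable}
The character of a tempered representation $\tpi$ of $\tG(E)$ of finite length is a locally integrable function.
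\end{proposition}

\begin{proof}
Let $\tpi$ have level $m$, and fix $r$. Constants may now depend on $E$ and $\tpi$.

\emph{Step 1. A resolution of the identity.}
For a facet $\cF$ of the building, let $e_\cF$ be the idempotent of the Moy--Prasad group $G_{\cF,m+}$.
Fix a point $x_0$ in the standard open alcove $C_0$. Let $|C|$ be the distance from an alcove $C$ to $C_0$.
Among the alcoves whose closure contains $\cF$, let $C(\cF)$ be the nearest to $C_0$. Put
\[
z_C=\sum_{C(\cF)=C}(-1)^{\dim\cF}e_\cF.
\]
We claim that there is $c'$ such that
\begin{equation}\label{eq:vanish}
z_Ce_N=0\qquad\text{if }|C|\ge c'(N+1).
\end{equation}
Work in an apartment containing $C$ and $C_0$. The facets in the sum are the faces $\cF_J$ of $C$ cut out by sets $J$ of simple affine roots of $C$ that are positive at $x_0$.
On each irreducible factor, a fixed positive combination of the simple affine roots equals $1$. So if $|C|\ge c'(N+1)$, some simple affine root $\beta$ has $\beta(x_0)>N+1$, and another root of the same factor is negative at $x_0$.
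Thus the sets $J$ come in pairs $J$, $J\cup\{\beta\}$.
The group $G_{\cF_J,m+}$ is generated by its normal subgroup $G_{\cF_{J\cup\{\beta\}},m+}$ and the root groups of the affine roots $\beta'+m$, with $\beta'\in\Z_{>0}\beta+\Z_{\ge0}J$.
These root groups lie in $K_N$, because $\beta'(x_0)>N+1$. So $e_{\cF_J}e_N=e_{\cF_{J\cup\{\beta\}}}e_N$, and the terms cancel in pairs.

By \cite{BKV}, the sums $\sum_{\cF\subset\Sigma}(-1)^{\dim\cF}e_\cF$ over large finite convex subcomplexes $\Sigma$ converge to the projector onto depth at most $m$. If $\Sigma\supset C_0$, such a sum equals $\sum_{C\subset\Sigma}z_C$. Hence $\sum_Cz_C=1$ on $\tpi$, the sum being finite on each vector.

\emph{Step 2. Removing the very regular elements.}
Choose $\epsilon>0$ small. Put $Y_C=\{\gamma\in\Omega_r:v(D(\gamma))>\epsilon|C|\}$ for large $|C|$, and $Y_C=\Omega_r$ for the finitely many other alcoves.
Let $f$ be supported in $\Omega_r$ and invariant under conjugation by $K$.
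By Proposition~\ref{prop:constancy} and \eqref{eq:vanish}, the operator $z_C$ kills $\tpi(f\mathbf 1_{\Omega_r\setminus Y_C})$. So
\[
\tr\tpi(f)=\sum_C\int_{Y_C}f(\gamma)\tr(z_C\tpi(\gamma))\,d\gamma.
\]
It suffices to prove that
\begin{equation}\label{eq:sum}
\sum_C\int_{Y_C}|\tr(z_C\tpi(\gamma))|\,d\gamma<\infty.
\end{equation}

\emph{Step 3. The estimate.}
Let $\Xi$ be Harish-Chandra's function, extended by $\Xi(x\theta)=\Xi(x)$.
Write $C=g_CC_0$, and $g_C\in KaK$ with $a^{-1}B(\cO)a\subset K$.
By temperedness, $|\tr(z_C\tpi(\gamma))|\ll\Xi(g_C^{-1}\gamma g_C)$. As $Y_C$ is stable under conjugation by $K$, the term of $C$ in \eqref{eq:sum} is $\ll\int_{Y_C}\Xi(a^{-1}\gamma a)\,d\gamma$.
The integrand is right $B(\cO)$-invariant. So this is
\[
\ll\sup_{\gamma\in\Omega_r}\vol\{b\in B(\cO):\gamma b\in Y_C\}\cdot\int_{\Omega_r}\Xi(a^{-1}\gamma a)\,d\gamma.
\]
The last integral is $\ll\Xi(a)^2$, by the formula $\int_K\Xi(xky)\,dk=\vol(K)\,\Xi(x)\Xi(y)$.

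For every $\gamma\in\Omega_r$, the function $b\mapsto D(\gamma b)$ is a Laurent polynomial of bounded degree. It is nonzero by the surjectivity in Lemma~\ref{lem:submersion}. By compactness, its largest coefficient is bounded below.
For such polynomials $P$ we have $\vol\{|P|\le t\}\ll t^{\eta}$ with a uniform $\eta>0$. In one variable this follows by factoring $P$, and the general case follows by induction on the number of variables.
Hence the term of $C$ is $\ll q^{-\eta\epsilon|C|}\,\Xi(g_C)^2$.
The $g_C$ lie in distinct cosets of an Iwahori subgroup, and $\Xi^2$ is integrable against any exponentially decreasing weight \cite[II.1]{Wal}. This proves \eqref{eq:sum}.
\end{proof}

\begin{corollary}\label{cor:independence}
The characters of inequivalent irreducible tempered representations of $G(E)$, or their extensions to $\tG(E)$, are linearly independent on any open subset whose complement has measure zero.
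\end{corollary}

\section{Formal degrees and ramification}

In this section $q$ is fixed, and $E$ runs over all $p$-adic fields with residue field of order $q$. All constants are independent of $E$.

\begin{lemma}\label{lem:degree}
For every $M>0$ there is $m$ such that each discrete series representation $\sigma$ of $\rG_2(E)$ with $d(\sigma)\le M$ has level $m$.
\end{lemma}

\begin{proof}
Let $J_0\subset K$ be a pro-$p$ Iwahori subgroup. Its irreducible smooth representations are monomial and have dimension a power of $p$.
We first show that such a representation $\tau$ with $\dim\tau<p^N$ is trivial on $K_{4b+2}$, where $q^b>(p^N)!$.

Let $J$ be the normal core of a subgroup from which $\tau$ is induced by a character. Then $[J_0:J]<q^b$, and $\tau$ is trivial on $[J,J]$.
For a root $\alpha$, choose a cocharacter $\nu$ with $\langle\alpha,\nu\rangle=1$.
Since $1+\fp^{b+1}$ has index $q^b$ in $1+\fp$, the group $J$ contains an element $t=\nu(z)$ with $1\le v(z-1)\le b$.
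We have $[t,x_\alpha(y)]=x_\alpha((z-1)y)$. Taking $y\in\fp$ gives $x_\alpha(\fp^{b+1})\subset J$. Taking $y\in\fp^{b+1}$ then gives $x_\alpha(\fp^{2b+1})\subset[J,J]$.
The groups $x_{\pm\alpha}(\fp^{2b+1})$ generate a group containing $\alpha^\vee(1+\fp^{4b+2})$. As $\rG_2$ is simply connected, we get $K_{4b+2}\subset[J,J]$.

The Euler--Poincar\'e function of $\sigma$ is a pseudo-coefficient, and its value at $1$ is the formal degree; see \cite[III.4]{SS} and \cite[Section 7.7]{Mey}. That is,
\[
d(\sigma)=\sum_{\cF}(-1)^{\dim\cF}\frac{\dim\sigma^{U_\cF}}{\vol(P_\cF)}.
\]
Here $\cF$ runs over the faces of the alcove fixed by $J_0$, the group $P_\cF\supset J_0$ is its parahoric subgroup, and $U_\cF$ is a suitable open normal subgroup of $P_\cF$.
If $\sigma$ has no $K_{4b+2}$-fixed vector, every irreducible constituent of $\sigma|_{J_0}$ has dimension divisible by $p^N$. Then so does every $\sigma^{U_\cF}$.
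The volumes $\vol(P_\cF)$ are rational numbers depending only on $q$. Since $d(\sigma)>0$, it follows that $d(\sigma)\ge c\,p^N$, with $c>0$ depending only on $q$.
\end{proof}

\begin{proposition}\label{prop:depth}
Let $\phi$ be a tempered parameter for $\rG_2(E)$.
\begin{enumerate}
\item For every $n$ there is $m$ such that, if $\phi$ is $n$-ramified, all members of $\Pi_\phi$ have level $m$.
\item For every $m$ there is $n$ such that, if one member of $\Pi_\phi$ has level $m$, then $\phi$ is $n$-ramified.
\end{enumerate}
\end{proposition}

\begin{proof}
If $\phi$ is not discrete, this follows from Theorem~\ref{thm:zero}(1) and depth preservation for $\GL_1$ and $\GL_2$.
Let $\phi$ be discrete, and let $a$ be the Artin conductor of $\Ad\circ\phi$.
If $\phi$ is $n$-ramified, then $a\le14(n+2)$. Conversely $\phi$ is $(a+1)$-ramified, because $\Ad$ is faithful. We have
\[
|\gamma(0,\Ad\circ\phi,\psi)|=q^{a/2}\,|L(1,\Ad\circ\phi)/L(0,\Ad\circ\phi)|.
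\]
The ratio of $L$-values is bounded above and below in terms of $q$.
This is clear except for the factors $1-\zeta$, where $\zeta$ is an eigenvalue of Frobenius on the Lie algebra of the centralizer of $\phi(I_E\times\SL_2(\C))$.
Frobenius has finitely many fixed points on this reductive group, so its identity component is a torus \cite[10.12]{Ste68}, of rank at most two. Hence $\zeta$ has order $2$, $3$, $4$ or $6$, and $|1-\zeta|\ge1$.

By \eqref{eq:HII}, the ratio $d(\sigma)/q^{a/2}$ is therefore bounded above and below for $\sigma\in\Pi_\phi$.
Now (1) follows from Lemma~\ref{lem:degree}. Part (2) follows from the bound $d(\sigma)\le\vol(K_m)^{-1}$, which the Plancherel formula gives for $\sigma$ of level $m$.
\end{proof}

\section{Close local fields}\label{sec:close}

\subsection{Convergence}

An \emph{approximation} of $F$ is a sequence of $p$-adic fields $F_i$, with uniformizers $\varpi_i$ and isomorphisms $\cO_{F_i}/(\varpi_i^{n_i})\cong\cO_F/(\varpi^{n_i})$ sending $\varpi_i$ to $\varpi$, where $n_i\to\infty$.
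Approximations exist, and we fix one. Statements involving $i$ are meant for all large $i$.

For $x_i\in F_i$ and $x\in F$, write $x_i\to x$ if there is $r$ such that $\varpi_i^rx_i$ and $\varpi^rx$ are integral and, for each $n$, eventually agree modulo $\fp^n$.
The germs of convergent sequences form a local ring $R$ with residue field $F$. It is henselian by Hensel's lemma in the fields $F_i$.
For an affine scheme $X$ of finite type over $\Z$, the set $X(R)$ consists of the germs of convergent sequences $x_i\in X(F_i)$. If $X$ is smooth, then $X(R)\to X(F)$ is surjective.

Functions $u_i$ on $X(F_i)$ \emph{converge} to a function $u$ on $X(F)$ if $x_i\to x$ implies $u_i(x_i)=u(x)$ for large $i$.
Every bounded sequence of points has a convergent subsequence. So for smooth $X$ a diagonal argument gives the following two facts.
\begin{itemize}
\item If $u_i\to u$ and $x_i\to x$, then $u_i$ is constant on a ball about $x_i$ of radius independent of $i$.
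\item If $u_i\to u$ are functions on a group or twisted space, with uniformly bounded supports, then they have a common level and $\int u_i=\int u$.
\end{itemize}

Deligne \cite{Del} constructs isomorphisms $W_F/I_F^{n_i}\cong W_{F_i}/I_{F_i}^{n_i}$, which preserve the ramification filtration and the local factors.
So a parameter $\phi$ over $F$ gives parameters $\phi_i$ over $F_i$ with the same image.
A finite separable extension $L/F$ gives extensions $L_i/F_i$ that approximate $L$, compatibly with Galois actions and with class field theory.
The ring $R_L$ of convergent sequences in the $L_i$ is the finite \'etale $R$-algebra with residue field $L$.

For split $G$ and fixed $m$, Kazhdan \cite{Kaz2} constructs isomorphisms $f\mapsto f_i$ between the Hecke algebras of level $m$ of $G(F)$ and $G(F_i)$. They match the double cosets of convergent sequences, so $f_i\to f$.
An irreducible representation $\pi$ of $G(F)$ thus gives irreducible representations $\pi_i$ of $G(F_i)$, and we write $\pi_i\to\pi$.
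The isomorphisms respect involutions, values at $1$, Cartan cells and pinned automorphisms.
Hence they preserve temperedness, square-integrability, formal degrees, supercuspidality and canonical extensions.
They match the Bernstein centres, and so preserve the relation of having the same cuspidal support.
By \cite[Sections 4--7]{Gan}, they are also compatible with genericity, parabolic induction, Plancherel measures, and the local Langlands correspondence for $\GL_n$.

\begin{lemma}\label{lem:reps}
\begin{enumerate}
\item In the setting of Section~\ref{sec:regularity}, if $\pi_i\to\pi$, then the characters, or canonical twisted characters, converge on the regular set.
\item For $\PGSO_8$, if $\pi_i\to\pi$, then $\lambda(\pi_i)=\lambda(\pi)_i$.
\item For $H=\PGL_3$ or $\SO_4$, the packet of $\phi^H_i$ converges to that of $\phi^H$, with the coefficients in $S^H_{\phi^H}$. Over any of our fields, if a member of the packet has level $m$, then the parameter is $m$-ramified.
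\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\gamma_i\to\gamma$ be regular. These elements lie in $\Omega_{r,d}$ for fixed $r$ and $d$. By Proposition~\ref{prop:constancy}, the character values are the traces of $e_N*\gamma_i*e_N$ and $e_N*\gamma*e_N$ for a fixed $N$. These correspond under Kazhdan's isomorphism.

(2) For each of the finitely many $\tau$ with $\phi_\tau^\vee\subset\lambda(\pi)$, we have $\mu(s,\tau_i,\pi_i)=\mu(s,\tau,\pi)$. By Section~\ref{sec:std}, $\lambda(\pi_i)$ contains $\lambda(\pi)_i$. Both have dimension $8$.

(3) For $\PGL_3$, use the results for $\GL_3$, including depth preservation.
Let $\Pi$ be an irreducible representation of $\GSO_4(E)$, and write $K'_m$ for the congruence subgroups of $\GSO_4(E)$.
The space $\Pi^{K_m}$ is a sum of eigenspaces of $K_m'/K_m\cong1+\fp^m$. If it is nonzero, a twist of $\Pi$ has level $m$. This gives the last assertion.

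Suppose that $\Pi$ has level $m$. By irreducibility, an eigencharacter on $\Pi^{K_m}$ is trivial on $K'_m\cap gK'_mg^{-1}$ for some $g$.
By the Cartan decomposition, this group contains a conjugate of the torus part of $K_m'$, which maps onto $1+\fp^m$. So $\Pi^{K_m}=\Pi^{K'_m}$.
The constituents of $\Pi|_{\SO_4}$ are conjugate under elements $(\diag(a,1),1)$ with $v(a)\in\{0,1\}$, so all have level $m+1$.
For $h$ of level $m+1$ we have $\tr\Pi(h)=\tr\Pi(h*e_{K'_{m+1}})$. The convergence therefore follows from the case of $\GL_2$.
\end{proof}

\subsection{Transfer factors}

\begin{proposition}\label{prop:factors}
Let $(\delta_i,\gamma_i)$ be related regular pairs converging to a regular pair $(\delta,\gamma)$. Then $\Delta(\delta_i,\gamma_i)=\Delta(\delta,\gamma)$.
\end{proposition}

\begin{proof}
We first treat the pairing of \cite[Appendix A.3]{KS99}, which includes the Tate--Nakayama and Langlands pairings.
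Let $T_1\to T_2$ be a homomorphism of tori over $R$, split by $R_L$ for a finite Galois extension $L/F$.
Let $z$ be a $1$-hypercocycle of $\Gal(L/F)$ in $T_1(R_L)\to T_2(R_L)$, with specializations $z_i$ and $z_F$.
Let $A\in H^1(W_F,\widehat T_2\to\widehat T_1)$, with transports $A_i$. We claim that
\begin{equation}\label{eq:pairing}
\langle z_i,A_i\rangle=\langle z_F,A\rangle.
\end{equation}
Embed $T_1$ in $T_1'=\operatorname{Res}_{R_L/R}T_1$, and put $T_2'=(T_2\times T_1')/T_1$.
The map to $T_1'\to T_2'$ and its dual are quasi-isomorphisms, so $A$ lifts to the new dual complex.
Since $T_1'(R_L)$ is an induced module, the image of $z$ comes from a point $y\in T_2'(R)$.
By functoriality, \eqref{eq:pairing} reduces to the Langlands pairing of $y$ with a class in $H^1(W_F,\widehat T_2')$.
Every character of $T_2'(F)$ extends to $T_2'(L)$, so this class is the corestriction of a homomorphism $W_L\to\widehat T_2'$. The pairing is then computed by class field theory for $L$.
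All the dual cocycles and relations used factor through one quotient $W_F/I_F^n$. So \eqref{eq:pairing} follows from Deligne's compatibility with class field theory.

Now regard the sequence as a related pair over $R$. We can make all the choices in the definition of $\Delta$ over $R$, or over some $R_L$, because $R$ is henselian and the schemes of choices are smooth.
This applies to the admissible embedding of the centralizer of $\delta$, which exists over $F$ by Steinberg's cross-section for $G^\theta$.
It applies to the elements conjugating the pinned torus to the chosen one, and $\gamma$ into the corresponding twisted torus.
It also applies to $a$-data: for a symmetric root take $y-\bar y$, where $y$ lifts a generator of the separable quadratic extension attached to it.
Choose $\chi$-data over $F$ and transport them by Deligne's isomorphism.

The terms $\Delta_{\mathrm I}$ and $\Delta_{\mathrm{III}}$ are pairings of cocycles defined over $R_L$ with dual classes. These classes are constructed from $s_H$, the $\chi$-data and the Galois action on the root datum, so they correspond under transport.
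The term $\Delta_{\mathrm{II}}$ is a product of values of the $\chi$-data on units of rings $R_{L'}$. So \eqref{eq:pairing} applies to every term.
\end{proof}

\begin{lemma}\label{lem:limits}
\begin{enumerate}
\item If stable functions $u_i$ on $H_{\reg}(F_i)$ converge to $u$, then $u$ is stable and $u_i^{\tG}\to u^{\tG}$.
\item If $f_i$ and $h_i$ match for all large $i$, then $f$ and $h$ match.
\item If the stable orbital integrals of $h_i$ vanish at the non-elliptic regular elements, so do those of $h$.
\end{enumerate}
\end{lemma}

\begin{proof}
Two elements of $H_{\reg}(F)$ with the same image in $\fc_H$ lift to elements of $H(R)$ with the same image. So $u$ is stable.
For $\gamma\in\tG_{\reg}(R)$, the fibre of $\fc_H\to\fc$ over $\cN(\gamma)$ is a disjoint union of schemes $\operatorname{Spec}R_L$.
Its points over $F$ and over $F_i$ are therefore the specializations of its $R$-points, and these lift to $H(R)$. Proposition~\ref{prop:factors} now gives (1).

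Any $u\in C_c^\infty(\fc_{H,\reg}(F))$ is a combination of characteristic functions of balls. So it is the limit of functions $u_i$ with uniformly bounded supports in $\fc_{H,\reg}$.
Then $h_iu_i\to hu$ and $f_iu_i^{\tG}\to fu^{\tG}$, and (2) follows from Lemma~\ref{lem:weyl}.
For (3), use $u$ supported on non-elliptic classes. A torus over $R$ has the same Galois action over $F$ and $F_i$, so the $u_i$ are also supported on non-elliptic classes.
\end{proof}

\part{Proof of the endoscopic character relations}

\section{Convergence of the $L$-packets}\label{sec:limit}

Until Section~\ref{sec:GL}, the symbols $\Pi_\phi$ and $\Pi_{\iota\phi}$ over $F$ denote the limits constructed in the next theorem.

\begin{theorem}\label{thm:limit}
Let $\phi$ be a tempered parameter for $\rG_2(F)$.
The packets $\Pi_{\phi_i}$ and $\Pi_{\iota\phi_i}$ converge, with their labels, to sets $\Pi_\phi$ and $\Pi_{\iota\phi}$. All the assertions of Theorem~\ref{thm:zero} hold over $F$ for these sets.
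\end{theorem}

\begin{proof}
\emph{Step 1. Subsequences.}
Every subsequence has a further subsequence along which $\Pi_{\phi_i}$ converges with its labels.
If $\phi$ is not discrete, this follows from the compatibility with parabolic induction.
If $\phi$ is discrete, the packets have bounded level by Proposition~\ref{prop:depth}(1), and $\rG_2(F)$ has finitely many discrete series representations of that level.
Fix such a subsequence, and let $S$ be the limit of $S^{\rG_2}_{\phi_i}$. It is stable by Lemmas~\ref{lem:reps} and~\ref{lem:limits}.

If $\phi$ is discrete, then $S$ is nonzero at some elliptic regular element. To see this, let $\sigma$ belong to the limit packet.
Take a pseudo-coefficient of some $\sigma_i$, of the same level as $\sigma$ by \eqref{eq:morita}, and transport it to a function $h$ on $\rG_2(F)$.
Every $h_i$ is a pseudo-coefficient, so its non-elliptic regular orbital integrals vanish \cite{Kaz1}.
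By Lemma~\ref{lem:limits}(3) and Proposition~\ref{prop:integrable}, the nonzero number $S(h)$ is the integral of $Sh$ over the elliptic regular set.

\emph{Step 2. The packets of $\PGSO_8$.}
We show that $\Pi_{\iota\phi_i}$ converges along a further subsequence. If $\iota\circ\phi$ is not discrete, this follows from Theorem~\ref{thm:zero}(3) and the case of general linear groups.

Suppose that $\iota\circ\phi$ is discrete. Fix a character $\chi$ of $\cS_\phi$, and let $\pi_i\in\Pi_{\iota\phi_i}$ be the member with label $\chi$.
Each $s\ne1$ in $\cS_\phi$ defines a parameter $\phi^s$ for $\SO_4$. By \eqref{eq:fn} and Fourier inversion,
\[
|\cS_\phi|\,\Theta_{\tpi_i}=S^{\rG_2}_{\phi_i}\circ\cN+\sum_{s\ne1}\chi(s)\,\bigl(S^{\SO_4}_{\phi^s_i}\bigr)^{\tP},
\]
where $\Theta_{\tpi_i}$ is the character function. By Lemmas~\ref{lem:reps} and~\ref{lem:limits}, the right side converges to a function $\Theta$.

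Choose an elliptic $a\in\fc_{\reg}(F)$ with $S(a)\ne0$, and sum $\Theta$ over the classes $\gamma$ in $\cN^{-1}(a)$. This set is nonempty by Lemma~\ref{lem:norm}.
The map $\widehat T^{\theta}\to\widehat T/(1-\theta)\widehat T=\widehat{G_\gamma}$ has kernel of odd order, and $G_\gamma$ is anisotropic. So each $s\ne1$ defines a nontrivial character of $H^1(F,G_\gamma)$, and its term sums to zero.
Hence $\Theta(\gamma)\ne0$ for some $\gamma$.
Choose $\gamma_i\to\gamma$. Then $\Theta_{\tpi_i}$ is a nonzero constant on $K_n\gamma_iK_n$, for a fixed $n$. So $\pi_i$ has level $n$.
As the $\pi_i$ are square-integrable, they converge along a further subsequence.

Let $\Pi_{\iota\phi}$ be the set of irreducible tempered representations of $\PGSO_8(F)$ that satisfy \eqref{eq:char}.
By Lemma~\ref{lem:reps}(2), each member of a limit of $\Pi_{\iota\phi_i}$ lies in $\Pi_{\iota\phi}$.
By the same lemma and Theorem~\ref{thm:zero}(2), each $\pi\in\Pi_{\iota\phi}$ has $\pi_i\in\Pi_{\iota\phi_i}$, and so lies in that limit.
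Thus the limit is $\Pi_{\iota\phi}$, whatever the subsequence.

\emph{Step 3. The packets of $\rG_2$ and the labels.}
Passing to the limit in \eqref{eq:fn} for $(\tP,\rG_2)$ gives
\[
S\circ\cN=\sum_{\pi\in\Pi_{\iota\phi}}\Theta_{\tpi}
\]
on the regular set. Since $\cN$ is surjective on $F$-points, $S$ does not depend on the subsequence.
By Corollary~\ref{cor:independence}, neither do the limit packet and the numbers $\dim\rho_\sigma$.

For $H\ne\rG_2$, any limit of $I^{\tG}_{\phi^H_i}$ along a subsequence equals $(S^H_{\phi^H})^{\tG}$ on the regular set.
By the same corollary, the numbers $\tr\rho_\sigma(s_H)$ and $\langle s_H,\pi\rangle$ do not depend on the subsequence. The former determine $\rho_\sigma$.
So the whole sequence converges with its labels, and \eqref{eq:fn} holds over $F$.
Proposition~\ref{prop:integrable} and Lemma~\ref{lem:weyl} turn \eqref{eq:fn} into the identity $I^{\tG}_{\phi^H}(f)=S^H_{\phi^H}(h)$ for all matching $f$ and $h$.

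\emph{Step 4. Exhaustion.}
The sets $\Pi_\phi$ are disjoint, since the $\Pi_{\phi_i}$ are.
A tempered representation of $\rG_2(F)$ that is not square-integrable is a constituent of some $\Ind\tau$, and so lies in a packet.
If $\sigma$ is square-integrable, the parameters of the $\sigma_i$ are discrete, and $n$-ramified for a fixed $n$ by Proposition~\ref{prop:depth}(2).
There are finitely many such parameters. So for some $\phi$ we have $\sigma_i\in\Pi_{\phi_i}$ for infinitely many $i$, and hence $\sigma\in\Pi_\phi$.
The remaining assertions of Theorem~\ref{thm:zero} are preserved by the isomorphisms of Deligne and Kazhdan.
\end{proof}

\section{Existence of the transfer}\label{sec:transfer}

Fix an endoscopic pair $(\tG,H)$.
The $n$-ramified tempered parameters of $H$ form finitely many \emph{families} $\phi^M\otimes\chi$. Here $\phi^M$ is a discrete parameter of a Levi subgroup $M$, and $\chi$ runs over the compact torus of unitary unramified characters of $M$.

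\begin{lemma}\label{lem:uniform}
Given $m$, there are $n$ and $i_0$ such that the following hold for all $i\ge i_0$ and all $f$, $h$ of level $m$.
\begin{enumerate}
\item For a tempered parameter of $H$ over $F$ or $F_i$ that is not $n$-ramified, both $S^H$ and $I^{\tG}$ vanish on functions of level $m$.
\item For an $n$-ramified tempered parameter $\phi^H$ over $F$, we have $S^H_{\phi^H_i}(h_i)=S^H_{\phi^H}(h)$ and $I^{\tG}_{\phi^H_i}(f_i)=I^{\tG}_{\phi^H}(f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Over $F_i$, we must bound the ramification of a parameter whose packet has a member of level $m$.
For $\rG_2$, $\SO_4$ and $\PGL_3$, use Proposition~\ref{prop:depth}(2) and Lemma~\ref{lem:reps}(3).
For $\PGSO_8$, apply Lemma~\ref{lem:reps}(2) to one representation in each Bernstein component of level $m$.
The assertion over $F$ follows by passing to the limit.

(2) For a single parameter, both equalities hold for large $i$, uniformly in $f$ and $h$, by Theorem~\ref{thm:limit} and Lemma~\ref{lem:reps}(3).
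Consider a family, parametrized by a compact torus $X$. Over $F_i$, both linear forms are trigonometric polynomials in $\chi$ for fixed test functions. For $I^{\tG}$ this follows from Theorem~\ref{thm:zero}(4) and the existence of transfer in characteristic zero.
Let $X_j$ be the set of $\chi$ for which the two forms, on functions of level $m$, are independent of $i\ge j$.
It is the zero set of a collection of trigonometric polynomials, and $X=\bigcup_jX_j$. By Baire's theorem some $X_j$ has an interior point, and so equals $X$.
\end{proof}

\begin{theorem}\label{thm:transfer}
\begin{enumerate}
\item Test functions $f$ on $\tG(F)$ and $h$ on $H(F)$ match if and only if $I^{\tG}_{\phi^H}(f)=S^H_{\phi^H}(h)$ for all tempered $\phi^H$.
\item Every $f$ matches some $h$.
\item Let $f$ be a spherical function on $\PGSO_8(F)$, and $b(f)$ its image in the spherical Hecke algebra of $\rG_2(F)$ under the map dual to $\iota$. The translate of $f$ to $\tP(F)$ by $\theta$ matches $b(f)$.
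\end{enumerate}
\end{theorem}

\begin{proof}
(1) Necessity is part of Theorem~\ref{thm:limit}. Conversely, suppose that the identities hold.
By Lemma~\ref{lem:uniform}, they hold for $f_i$, $h_i$ and all tempered parameters over $F_i$.
By Lemma~\ref{lem:density}, the function $h_i$ has the same stable orbital integrals as a transfer of $f_i$. Now apply Lemma~\ref{lem:limits}(2).

(2) Let $f$ have level $m$, and take $n$ as in Lemma~\ref{lem:uniform}.
Choose $m'\ge m$ such that the packets of all $n$-ramified parameters of $H(F_i)$ have level $m'$, for large $i$. This is possible because there are finitely many families, a non-discrete family lies in one Bernstein component, and packets converge.
Fix one large $i$, for which Lemma~\ref{lem:uniform} applies to both $m$ and $m'$.

Let $h'$ be a transfer of $f_i$, and replace it by a function of level $m'$ as in \eqref{eq:morita}.
This changes a stable trace of $h'$ only for a packet in which some members, but not all, have level $m'$.
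Such a packet is discrete, and there are finitely many of them. We restore their stable traces by adding multiples of pseudo-coefficients of level $m'$.
Transport the result to a function $h$ on $H(F)$. By Lemma~\ref{lem:uniform}, $f$ and $h$ satisfy the criterion in (1).

(3) If $\Pi_\phi$ or $\Pi_{\iota\phi}$ has a spherical member, then $\phi$ is unramified.
For unramified $\phi$, both packets are the sets of constituents of unramified principal series, and each has one spherical member.
The group $S_3$ acts on the spherical line by a character, so $\theta$ acts trivially on it.
Both sides of the identity in (1) are then the value of the Satake transform of $f$ at $\iota\circ\phi$.
\end{proof}

\part{Global harmonic analysis}

\section{Comparison with the Genestier--Lafforgue parameters}\label{sec:GL}

Fix an isomorphism $\overline{\mathbb Q}_\ell\cong\C$ with $\ell\ne p$. We use the following results of \cite{Laf,GeL}.
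The map $\cL$ is compatible with parabolic induction and with automorphisms of the group. For $\GL_n$ it is the semisimplified local Langlands correspondence.
A cuspidal automorphic representation of a split semisimple group over a global function field has a Galois parameter. At every place, the semisimplification of this parameter is $\cL$ of the local component.

In this section we use only the pair $(\tP,\rG_2)$. We write $I_\phi$ and $S_\phi$ for its two distributions. Matching means that $O^{\st}(a,f)=O^{\st}(a,h)$ for all regular $a\in\fc$.

\subsection{Local test functions}

\begin{lemma}\label{lem:pseudo}
Let $\phi$ be discrete and $\sigma\in\Pi_\phi$. There are matching functions $f$ and $h$ with $S_\phi(h)\ne0$ such that, for all irreducible $\sigma'$ and $\tpi'$,
\[
\tr\sigma'(h)\ne0\ \Longrightarrow\ \cL(\sigma')=\cL(\sigma),\qquad
\tr\tpi'(f)\ne0\ \Longrightarrow\ \lambda(\pi')=\lambda_\phi.
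\]
\end{lemma}

\begin{proof}
Let $\Pi_\phi$ and $\Pi_{\iota\phi}$ have level $m$, and fix a large $i$ as in Lemma~\ref{lem:uniform}.
Over $F_i$, the character $I_{\phi_i}$ is elliptic \cite[Theorem 16.1]{Tak1}.
Let $f'$ be a pseudo-coefficient for it \cite[Sections 7.2--7.3]{MW18}. Thus $f'$ kills the properly induced characters, and its trace on a tempered character is the elliptic inner product with $I_{\phi_i}$.
Let $h'$ be a pseudo-coefficient of $\sigma_i$.
Transfer from $\rG_2$ preserves elliptic inner products \cite[Proposition 15.1]{Tak1}. So $I_{\phi'}(f')$, like $S_{\phi'}(h')$, is nonzero exactly for $\phi'=\phi_i$. Scale $f'$ to make these two values equal.

By the Langlands classification, an irreducible twisted character is a combination of properly induced characters and of tempered characters with the same cuspidal support.
Elliptic characters with different cuspidal supports are orthogonal \cite[Section 7.3]{MW18}.
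So a representation on which $f'$ has nonzero trace has the cuspidal support of a member of $\Pi_{\iota\phi_i}$. The same holds for $h'$ and $\sigma_i$.
By \eqref{eq:morita}, we may assume that both functions have level $m$.
Their transports to $F$ match, by Lemma~\ref{lem:uniform} and Theorem~\ref{thm:transfer}(1). They have the required properties, since $\cL$ and $\lambda$ depend only on cuspidal supports.
\end{proof}

\begin{lemma}\label{lem:cuspidal}
Suppose that $q\ge3$. There are matching functions $f$ and $h$ that are matrix coefficients of supercuspidal representations, such that $O^{\st}(\cdot,h)$ is not identically zero.
\end{lemma}

\begin{proof}
Let $\zeta$ be a root of unity of order $q^2-q+1$, and put $t=\diag(\zeta,\zeta^{q^2},\zeta^{q^4})\in\SL_3(\C)\subset\rG_2(\C)$.
A Coxeter element conjugates $t$ to $t^q$. This gives a tame parameter $\phi$, trivial on $\SL_2(\C)$.
Since $q$ has order $6$ modulo $q^2-q+1$, we have $\Std\circ\phi=\rho\oplus\eta$, with $\rho$ irreducible of dimension $6$.
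The character $\eta$ is nontrivial, since otherwise $\phi$ would factor through $\SL_3(\C)$ and $\rho$ would be reducible.

Thus $\lambda_\phi$ has no nonzero isotropic subrepresentation. As $\lambda=\Std\circ\cL$, every $\pi\in\Pi_{\iota\phi}$ is supercuspidal.
The parameter $\phi$ is discrete and trivial on $\SL_2(\C)$, so the generic member $\sigma$ of $\Pi_\phi$ is supercuspidal. This holds over $F_i$ by \cite{HKT,GS}, and hence over $F$.
Take matrix coefficients $f$ and $h$ with $\tr\tpi(f)=\tr\sigma(h)=1$ and with zero trace on all other irreducible representations.
They match by Theorem~\ref{thm:transfer}(1). Since $S_\phi$ is a stable locally integrable function and $S_\phi(h)=1$, the last assertion follows.
\end{proof}

\subsection{A simple stable trace formula}

Let $k$ be a global function field with adele ring $\A$, and let $w_1\ne w_2$ be places of $k$. Let $\tG$ be $\rG_2$ or $\tP$.
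We regard test functions as measures. For $f=\otimes f_w$ on $\tG(\A)$, with almost all $f_w$ equal to the spherical unit, define an operator on functions on $G(k)\backslash G(\A)$ by
\[
\mathsf R(f)\varphi(x)=\int_{\tG(\A)}f(\gamma)\,\varphi(\theta^{-1}x\gamma)\,d\gamma.
\]
A point $a\in\fc_{\reg}(k)$ defines an Artin representation $X_a$ on $X^*(T_0)\otimes\C$.

\begin{proposition}\label{prop:trace}
Suppose that $f_{w_1}$ is a supercuspidal matrix coefficient. Suppose that $f_{w_2}$ is supported on elliptic regular elements, and that $O(\gamma,f_{w_2})$ depends only on $\cN(\gamma)$.
Then $\mathsf R(f)$ has finite rank, its image is cuspidal, and
\[
\tr\mathsf R(f)=c\sum_aL(1,X_a)\prod_wL_w(1,X_a)^{-1}\,O^{\st}(a,f_w).
\]
Here $a$ runs over the points of $\fc_{\reg}(k)$ that are elliptic at $w_2$, the sum is finite, and $c\ne0$ depends only on $k$.
\end{proposition}

\begin{proof}
We follow the simple trace formula of Deligne--Kazhdan \cite{DKV} and the usual stabilization of regular elliptic terms.
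The condition at $w_1$ makes the image cuspidal. It is finite-dimensional, because it consists of cusp forms of fixed level.
The trace is the integral of the kernel $\sum_{\gamma\in\tG(k)}f(x^{-1}\gamma x)$. By the condition at $w_2$, only regular $\gamma$ with anisotropic centralizer occur. Thus
\[
\tr\mathsf R(f)=\sum_\gamma\vol(G_\gamma(k)\backslash G_\gamma(\A))\int_{G_\gamma(\A)\backslash G(\A)}f(x^{-1}\gamma x)\,dx,
\]
summed over $G(k)$-classes. Their norms lie in a compact subset of $\fc(\A)$, so only finitely many norms occur.

Fix a norm $a$. By Lemma~\ref{lem:norm}, there is a rational $\gamma$ above it. Put $Z=G_\gamma$, with its Tamagawa measure, and $\Gamma=\Gal(k^{\mathrm{sep}}/k)$.
The rational classes above $a$ are indexed by $H^1(k,Z)$, and the adelic classes by $\bigoplus_wH^1(k_w,Z)$.
Tate--Nakayama duality gives the exact sequence
\[
1\to\ker^1(k,Z)\to H^1(k,Z)\to\bigoplus_wH^1(k_w,Z)\to\operatorname{Hom}(\widehat Z^{\,\Gamma},\C^\times).
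\]
Ono's formula gives $\vol(Z(k)\backslash Z(\A))=|\widehat Z^{\,\Gamma}|/|\ker^1(k,Z)|$; see \cite{Oes}.
By Fourier inversion, the contribution of $a$ is the sum of the adelic $\kappa$-orbital integrals of $f$, over $\kappa\in\widehat Z^{\,\Gamma}$.

Since $Z$ is anisotropic at $w_2$, each $\kappa\ne1$ defines a nontrivial character of $H^1(k_{w_2},Z)$. Its term vanishes by the hypothesis on $f_{w_2}$.
The term $\kappa=1$ is the stated product, by the definition of the Tamagawa measure and the product formula for $D(a)$. Here we use that $X^*(Z)\otimes\C\cong X_a$ for both spaces $\tG$.
\end{proof}

\subsection{Completion of the proof}

\begin{theorem}\label{thm:GL}
For every tempered parameter $\phi$ of $\rG_2(F)$ and every $\sigma\in\Pi_\phi$, we have $\cL(\sigma)=\phi^{\sss}$.
\end{theorem}

\begin{proof}
By compatibility with parabolic induction, we may assume that $\phi$ is discrete.
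Take $k=\mathbb F_q(t)$, a place $w_0$ with $k_{w_0}\cong F$, and two further places $w_1$, $w_2$, with $w_1$ of degree at least two.
The results of the previous sections apply to every completion of $k$.
At $w_0$ and $w_1$, choose matching functions $f_w$ and $h_w$ by Lemmas~\ref{lem:pseudo} and~\ref{lem:cuspidal}, respectively.

At each of these two places, $O^{\st}(\cdot,h_w)$ is nonzero on a nonempty open set. By weak approximation on $\fc\cong\A^2$, there is $a_0\in\fc_{\reg}(k)$ that lies in both sets and is elliptic at $w_2$.
At the finitely many other places $w\ne w_2$ where $a_0\notin\fc_{\reg}(\cO_w)$, choose $f_w$ with $O^{\st}(a_0,f_w)\ne0$, and let $h_w$ be a transfer.
At the remaining places $w\ne w_2$, take the spherical units. They match by Theorem~\ref{thm:transfer}(3), and their stable orbital integrals at $a_0$ are positive by Lemma~\ref{lem:norm}(1).

Let $U$ be a small compact open neighbourhood of $a_0$ in the elliptic regular part of $\fc(k_{w_2})$.
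As $\cN$ is a submersion, on each of the two spaces there is a function supported above $U$ with orbital integrals
\[
\mathbf 1_U(\cN(\gamma))/|H^1(k_{w_2},G_\gamma)|.
\]
These are $f_{w_2}$ and $h_{w_2}$, and they match.
Shrinking $U$, we may assume that $a_0$ is the only rational point that contributes in Proposition~\ref{prop:trace}. Then $\tr\mathsf R(h)\ne0$.

Let $V$ be a finite set of places outside which we used the units. Let $f^V$ be any spherical function on $\PGSO_8(\A^V)$.
Proposition~\ref{prop:trace} and Theorem~\ref{thm:transfer}(3) give
\[
\tr\mathsf R(f_V\otimes f^V\theta)=\tr\mathsf R(h_V\otimes b(f^V)).
\]
Both sides are finite linear combinations of characters of the Hecke algebra, evaluated at $f^V$, and the right side is not identically zero.
By linear independence, some character occurs on both sides with a nonzero coefficient.
So there are cuspidal representations $\Sigma$ of $\rG_2(\A)$ and $\Pi$ of $\PGSO_8(\A)$, the latter $\theta$-invariant, such that $\iota$ carries the Satake parameters of $\Sigma$ outside $V$ to those of $\Pi$, and
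\[
\tr\Sigma_{w_0}(h_{w_0})\ne0,\qquad\tr\widetilde\Pi_{w_0}(f_{w_0})\ne0.
\]
Let $r_\Sigma$ and $r_\Pi$ be their Galois parameters. By the Chebotarev density theorem, $\Std\circ r_\Pi\cong\mathbf 1\oplus\Std\circ r_\Sigma$.
Restricting to $w_0$ and using Lemma~\ref{lem:pseudo}, we obtain
\[
\mathbf 1\oplus\Std\circ\cL(\sigma)=\mathbf 1\oplus\Std\circ\cL(\Sigma_{w_0})=\lambda(\Pi_{w_0})=\lambda_\phi.
\]
Hence $\cL(\sigma)=\phi^{\sss}$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:second}]
The limit packets of $\rG_2(F)$ partition the tempered dual, and $\phi^{\sss}$ determines a tempered $\phi$. So Theorem~\ref{thm:GL} identifies them with the sets $\Pi_\phi$ of Theorem~\ref{thm:main}.

The limit packet of $\PGSO_8(F)$ is defined by \eqref{eq:char}. This says that each of the three $8$-dimensional representations of $\Spin_8(\C)$ composes with $\cL(\pi)$ to give $\lambda_\phi$.
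It holds if $\cL(\pi)=\iota\circ\phi^{\sss}$.
Conversely, if it holds, then $\cL(\pi)$ fixes a non-isotropic vector in two of these representations. The stabilizer of such a pair is conjugate to $\rG_2(\C)$, as in \cite[Section 34]{Tak1}.
Since $\Std$ determines parameters for $\rG_2$, we get $\cL(\pi)=\iota\circ\phi^{\sss}$. So the limit packet is the set $\Pi_{\iota\phi}$ of Theorem~\ref{thm:main}.

It remains to check that the bijection $\sigma\mapsto\rho_\sigma$ is unique. By Theorem~\ref{thm:transfer}(2), the identities determine the character of $\rho_\sigma$ away from the identity element.
Two irreducible characters that agree there differ by a multiple of the regular character, and so are equal.
All the other assertions are contained in Theorems~\ref{thm:limit} and~\ref{thm:transfer}.
\end{proof}

\end{document}
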